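\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bv}{\mathbf v}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}[1]{\noindent{\bf Proof#1:} }
\newcommand{\ep}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Lyapunov Spectrum of Integrable Systems\\ with Weak Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a Liouville integrable Hamiltonian system with $n$ degrees of freedom, perturbed by white noise of amplitude $\eps$. Under non-degeneracy conditions, we prove that its $2n$ Lyapunov exponents are asymptotic to $c_k\eps^{2/3}$, where $c_1>\dots>c_n>0$ and $c_{2n+1-k}=-c_k$. Each $c_k$ is the average, over the Liouville tori, of an exponent of an explicit linear equation with nilpotent coefficients. This establishes the scaling law predicted by Lam and Kurchan, in any dimension and for the whole spectrum.

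Resonant tori and singular fibres are allowed. In particular, the periodic Toda lattice in a Langevin bath with small friction $\gamma$ has a simple Lyapunov spectrum of order $\gamma^{1/3}$ at every temperature. An analytic example shows that the law can fail when the singularities are too degenerate.
\end{abstract}

\section{Introduction}

Nearby orbits of an integrable system separate linearly in time, because neighbouring tori rotate with different frequencies. The linearized flow has a nilpotent generator and its Lyapunov exponents vanish. Since nilpotent matrices are very sensitive to perturbations, weak noise is expected to turn this linear separation into an exponential one, long before it changes the integrals of motion. This mechanism is used as a model of chaos in planetary systems and in nearly integrable chains, see \cite{lk}, \cite{gk}, \cite{go}.

Our purpose is to determine the resulting exponents. We first give the result informally and postpone the hypotheses to Section \ref{main}. Let $H$ be an integrable Hamiltonian on a symplectic manifold $M$ of dimension $2n$, with vector field $X_H$. Given vector fields $V_0,\dots,V_d$ and independent Brownian motions $W^l$, consider
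\begin{equation}\label{sde}
dx=\big(X_H(x)+\eps^2V_0(x)\big)\,dt+\eps\sum_{l=1}^dV_l(x)\circ dW^l .
\end{equation}
Let $\lambda_1(\eps)\geq\dots\geq\lambda_{2n}(\eps)$ be the Lyapunov exponents of a stationary solution.

Pinsky and Wihstutz \cite{pw} found that a noisy $2\times2$ nilpotent matrix has an exponent of order $\eps^{2/3}$. For one degree of freedom, Baxendale and Goukasian \cite{bg} combined this scaling with averaging, and obtained $\lambda_1(\eps)\sim c\,\eps^{2/3}$ for a class of nonlinear oscillators. See \cite{ce} for a related planar problem. For arbitrary $n$, Lam and Kurchan \cite{lk} argued at a physical level of rigour that nonlinear integrable systems become chaotic under arbitrarily weak additive noise, with exponents proportional to the cube root of the variance. On the rigorous side, the method of \cite{bbp} gives lower bounds on $\lambda_1$ for certain weakly driven systems of any dimension, but not its asymptotics.

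We attach to each Liouville torus the linear equation
\begin{equation}\label{lim}
d\xi=\Omega\,\zeta\,ds,\qquad d\zeta=dB_s\,\xi,\qquad \xi,\zeta\in\R^n .
\end{equation}
Here $\Omega$ is the Hessian of $H$ in the actions, and $B_s$ is a matrix Brownian motion whose covariance is an average over the torus. If $\Lambda_1\geq\dots\geq\Lambda_{2n}$ are the exponents of (\ref{lim}) and $\nu$ is the limiting stationary measure, we prove
\begin{equation}\label{law}
\lambda_k(\eps)=\eps^{2/3}\int\Lambda_k\,d\nu+o(\eps^{2/3}),\qquad k=1,\dots,2n .
\end{equation}
Moreover the $2n$ integrals are distinct and non-zero.

There are three obstacles. First, resonant tori are dense when $n\geq2$, so the correctors of averaging theory have small divisors. We avoid correctors by working with weak limits of stationary measures on Grassmann bundles. Second, one has to identify these limits, for which we use the theory of random matrix products \cite{gr}, \cite{gm}, \cite{bq}.

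The third and main obstacle is that the nilpotent structure degenerates at the singular fibres, where the unperturbed flow may even be hyperbolic. A similar difficulty occurs for deterministic analytic nilpotent generators at points where the Jordan form changes. It is handled in \cite[Section 4]{j} by removing a neighbourhood of these points and balancing the two growth rates, with a loss in the exponent. We also balance two rates, but we cannot afford any loss. We construct an $\eps$-dependent metric on the whole of $M$ in which the growth rate, divided by $\eps^{2/3}$, is dominated by a fixed integrable function.

The Introduction ends with an example explaining the scaling. Section \ref{main} contains the statements. The metric is constructed in Section \ref{pre}, equation (\ref{lim}) is studied in Section \ref{nil}, and (\ref{law}) is proved in Section \ref{ave}. Section \ref{app} treats the applications and the counterexample.

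\subsection{About the role of shear}\label{ex}

On $\T\times\R$, where $\T=\R/2\pi\mathbb Z$, take non-zero constants $\Omega,b$ and
$$
d\theta=\Omega I\,dt,\qquad dI=\eps b\,(\cos\theta\,dW^1+\sin\theta\,dW^2).
$$
A tangent vector obeys $d\,\delta\theta=\Omega\,\delta I\,dt$ and $d\,\delta I=\eps b\,\delta\theta\,d\beta$, where $\beta$ is a Brownian motion. The substitution
\begin{equation}\label{scal}
\eta=\eps^{2/3},\qquad s=\eta t,\qquad \delta\theta=\xi,\qquad \delta I=\eta\,\zeta
\end{equation}
removes $\eps$ and gives (\ref{lim}) with $n=1$. A further rescaling shows that $\lambda_1=\gamma_0|\Omega b|^{2/3}\eps^{2/3}$ exactly, with a universal constant $\gamma_0>0$, see \cite{pw}.

Now consider a planar family of closed orbits $\{H=h\}$ of period $\tau(h)$, with noise fields $V_l=X_{K_l}$. The natural value of $b^2$ is the angular average of $\sum_l(\partial_\theta^2K_l)^2$. We have $\Omega=-(2\pi/\tau)^2\tau'/\tau$, and the area between two nearby orbits is $\tau\,dh$. The area average of the local rate is thus governed by
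\begin{equation}\label{plan}
|\Omega b|^{2/3}\,\tau\,dh=|\tau'(h)|^{2/3}\Big(\sum_l\oint(X_H^2K_l)^2\,dt\Big)^{1/3}dh .
\end{equation}
At an ordinary separatrix $|\tau'|$ is of order $1/|h|$, and (\ref{plan}) is integrable. At a degenerate one it need not be. Some hypothesis on the singularities is therefore to be expected.

An irreducibility hypothesis is needed as well. Take two independent copies of a planar system with non-constant local rate $\Lambda$. The top exponent is that of one copy, whereas (\ref{law}) would give the larger constant $\iint\max(\Lambda(x),\Lambda(x'))\,d\nu(x)\,d\nu(x')$.

\section{Main Result}\label{main}

Let $M$ be either $\R^{2n}$ or a compact connected symplectic manifold. It carries a Riemannian metric $g_0$ compatible with the symplectic form, Euclidean in the first case. Norms without a subscript refer to $g_0$.

\medskip\noindent{\bf H1:}
There is a smooth proper map $F=(F_1,\dots,F_n):M\to\R^n$ with $\{F_i,F_j\}=\{F_i,H\}=0$. Let $R=1+|F|^2$. The data $H$, $F_i$, $V_l$ are smooth, and each of their covariant derivatives of order $\geq0$ is bounded by $CR^C$ for some $C$.

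\medskip
The growth condition is void when $M$ is compact. We write $f\lesssim f'$ if $f\leq CR^Cf'$, with $C$ independent of the point and of $\eps\in(0,1]$.

\medskip\noindent{\bf H2:}
For each $\eps$, equation (\ref{sde}) has a stationary solution with law $\nu_\eps$, and $\nu_\eps\to\nu$ weakly as $\eps\to0$. Moreover $\nu_\eps\leq\fm$ for a fixed absolutely continuous measure $\fm$ under which all powers of $R$ are integrable.

\medskip
This holds for the Liouville measure if $M$ is compact and all $V_l$ preserve volume. Two other cases appear in the corollaries below. With $\Phi_t$ the solution of the variational equation along the stationary solution, the exponents are defined by
\begin{equation}\label{defl}
\lambda_1(\eps)+\dots+\lambda_k(\eps)=\lim_{t\to\infty}\frac1t\,\E\log\|\wedge^k\Phi_t\| .
\end{equation}
The limit exists by subadditivity. If $\nu_\eps$ is ergodic, as it is in both corollaries, these are the almost sure exponents.

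Let $\sigma(x)\geq0$ be the $n$-th singular value of $dF(x)$. It vanishes exactly at the singular points of $F$.

\medskip\noindent{\bf H3:}
(a) $\sigma^{-r}\in L^1(\fm)$ for all $0<r<2$.\\
(b) There is a function $\Delta=\Delta_0\circ F$, with $\Delta_0\in C^2(\R^n)$, such that $|\Delta|\lesssim\sigma$, $|\nabla\Delta|+|\nabla^2\Delta|\lesssim1$, and $|\Delta|^{-\kappa}\in L^1(\fm)$ for some $\kappa>0$.

\medskip
Part (a) is the actual restriction. Part (b) is automatic in the analytic and algebraic settings of the corollaries.

The open set $M_*=\{\Delta\neq0\}$ has full $\fm$-measure and is a union of compact regular fibres of $F$. It is covered by action-angle charts $(\theta,I)\in\T^n\times\mathcal U$. In such a chart, let $\langle\cdot\rangle$ denote the average in $\theta$, and set
$$
\omega=\partial_IH,\qquad \Omega=\partial_I^2H,\qquad (B^l)_{ij}=\partial_{\theta_j}(V_lI_i).
$$
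For fixed $I$, let $B_s$ be the Brownian motion in the real $n\times n$ matrices with
\begin{equation}\label{cov}
\E\,[(B_s)_{ij}(B_s)_{i'j'}]=s\sum_{l=1}^d\big\langle (B^l)_{ij}(B^l)_{i'j'}\big\rangle .
\end{equation}
It is non-degenerate in the space $\mathcal B$ spanned by the matrices $B^l(\theta,I)$, $l\geq1$, $\theta\in\T^n$. Equation (\ref{lim}) has the fundamental solution
\begin{equation}\label{Y}
dY=NY\,ds+L(dB_s)Y,\quad Y_0=1,\quad
N=\begin{pmatrix}0&\Omega\\0&0\end{pmatrix},\quad
L(B)=\begin{pmatrix}0&0\\B&0\end{pmatrix}.
\end{equation}
Its It\^o and Stratonovich forms agree because $L(B)L(B')=0$. Let $\Lambda_1\geq\dots\geq\Lambda_{2n}$ be its Lyapunov exponents. A change of chart conjugates (\ref{Y}) by a constant matrix, so the $\Lambda_k$ are functions on $M_*$, constant on each torus.

\medskip\noindent{\bf H4:}
For $\nu$-almost every torus, the Lie algebra $\mathfrak g$ generated by $N$ and $L(\mathcal B)$ contains $\mathfrak{sp}(2n,\R)$.

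\medskip
This implies Kolmogorov's condition $\det\Omega\neq0$, since $\mathfrak g$ annihilates $\{0\}\times\ker\Omega$. Conversely, it holds when $\det\Omega\neq0$ and $\mathcal B$ contains the symmetric matrices. Lemma \ref{lie} gives a much weaker sufficient condition.

\begin{thm}\label{th}
Assume {\bf H1}, {\bf H2} and {\bf H3}. Then $\lambda_k(\eps)=O(\eps^{2/3})$ for all $k$. If {\bf H4} also holds, then $\Lambda_k\in L^1(\nu)$ and
$$
\lim_{\eps\to0}\eps^{-2/3}\lambda_k(\eps)=c_k:=\int\Lambda_k\,d\nu,\qquad k=1,\dots,2n,
$$
with $c_1>\dots>c_n>0$ and $c_{2n+1-k}=-c_k$.
\end{thm}

In particular, for small $\eps$ the spectrum is simple and exactly $n$ exponents are positive.

\begin{cor}\label{c1}
Let $M$ be compact and let {\bf H1} hold, with $M$, its symplectic form and $F$ real analytic. Suppose that all singular points of $F$ are non-degenerate or, more generally, that $\sigma^{-r}$ is integrable for all $0<r<2$. Suppose that $V_1,\dots,V_d$ span every tangent space. Then {\bf H2} and {\bf H3} hold, so that Theorem \ref{th} applies.
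\end{cor}

Our second application concerns the Langevin equation at temperature $T>0$,
\begin{equation}\label{lan}
dq=p\,dt,\qquad dp=-\nabla U(q)\,dt-\gamma p\,dt+\sqrt{2\gamma T}\,dW,\qquad q,p\in\R^n,
\end{equation}
where $U\to+\infty$ at infinity. We call $H=|p|^2/2+U(q)$ {\em algebraically integrable} if it has commuting integrals $F_1=H,F_2,\dots,F_n$ which are polynomials either in $(q,p)$, or in $p$ and $e^{\pm a_1\cdot q},\dots,e^{\pm a_n\cdot q}$ for a basis $a_1,\dots,a_n$ of $\R^n$. We say that $U$ {\em splits} if $U(q_1+q_2)=U_1(q_1)+U_2(q_2)$ for some non-trivial orthogonal decomposition of $\R^n$.

\begin{cor}\label{c2}
Let $H$ be algebraically integrable, with $\sigma^{-r}$ locally integrable for all $0<r<2$ and $\det\Omega\neq0$ almost everywhere. Suppose that $U$ does not split. Then {\bf H1}--{\bf H4} hold for (\ref{lan}), with $\eps^2=\gamma$ and $\nu$ the Gibbs measure. Hence
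$$
\lambda_k=c_k\gamma^{1/3}+o(\gamma^{1/3}),\qquad c_1>\dots>c_n>0,\quad c_{2n+1-k}=-c_k .
$$
This applies, for all $n\geq2$ and $T>0$, to the periodic Toda lattice of $n+1$ particles, $U=\sum_{j\in\mathbb Z/(n+1)\mathbb Z}e^{q_j-q_{j+1}}$ on $\{\sum q_j=0\}$.
\end{cor}

\noindent{\bf Remarks:}\\
i) The centre of mass of the Toda lattice decouples and contributes the exponents $0$ and $-\gamma$.\\
ii) When $U$ splits, (\ref{lan}) is a product of independent systems. As seen in Section \ref{ex}, formula (\ref{law}) may then fail for the product.\\
iii) Hypothesis {\bf H3} cannot be dropped, even for analytic data. Proposition \ref{deg} gives an example with $\eps^{-2/3}\lambda_1(\eps)\to\infty$.\\
iv) The proof gives no rate for the error term, and no uniformity in $n$.

\section{Preliminary Estimates}\label{pre}

In this section we assume {\bf H1}--{\bf H3}. Let $\eta=\eps^{2/3}$, $\alpha=\min(1,\kappa/4)$, and
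$$
w=\eta\,(\Delta^2+\eta^2)^{\alpha/2}.
$$
This is a first integral of $X_H$. Direct differentiation gives
\begin{equation}\label{w}
\eta^{1+\alpha}\leq w\lesssim\eta,\qquad |\nabla w|\lesssim w/\eta\lesssim1,\qquad |\nabla^2w|\lesssim w/\eta^2\lesssim1/w .
\end{equation}
Let $X:\R^n\to T_xM$ be the map $Xu=\sum u_iX_{F_i}$. We have $dF\circ X=0$. Since $g_0$ is compatible, $X$ and $dF$ have the same singular values. Define a $C^2$ Riemannian metric on all of $M$ by
\begin{equation}\label{g}
g(v,v)=g_0(v,Av)+w^{-2}|dF(v)|^2,\qquad A=(w+XX^*)^{-1}.
\end{equation}
Away from the singular fibres it reproduces the scaling (\ref{scal}), as we check in Section \ref{ave}. For a symmetric $2$-tensor $S$, put $\|S\|_g=\sup_v|S(v,v)|/g(v,v)$. Let $\cL$ denote the Lie derivative.

\begin{lem}\label{met}
For $V\in\{V_0,\dots,V_d\}$,
$$
\|\cL_{X_H}g\|_g\lesssim\frac{w}{w+\sigma^2},\qquad
\|\cL_Vg\|_g\lesssim w^{-1},\qquad \|\cL_V^2g\|_g\lesssim w^{-2}.
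$$
\end{lem}

\pf{} Since $\|w+XX^*\|\lesssim1$, we have $|v|^2\lesssim g(v,v)$. We claim that also
\begin{equation}\label{key}
|Av|^2\leq\frac{g(v,v)}{w+\sigma^2}.
\end{equation}
If $\sigma=0$, this follows from $0<A\leq1/w$. If $\sigma>0$, then $\operatorname{Ran}X=\ker dF$. This space and its $g_0$-orthogonal complement are $A$-invariant and $g$-orthogonal, so we may treat them separately. On the first, $A\leq(w+\sigma^2)^{-1}$. On the second, $A=1/w$ and $|dF(v)|\geq\sigma|v|$, so that $g(v,v)\geq(w+\sigma^2)|v|^2/w^2$. This proves (\ref{key}).

The first term of $g$ is the inverse of the contravariant tensor
$$
\Gamma=w\,g_0^{-1}+\sum_iX_{F_i}\otimes X_{F_i}.
$$
The flow of $X_H$ preserves $w$, $dF_i$ and $X_{F_i}$. Therefore $\cL_{X_H}g=-w\,\Gamma^{-1}(\cL_{X_H}g_0^{-1})\Gamma^{-1}$, and $|\cL_{X_H}g(v,v)|\lesssim w|Av|^2$. With (\ref{key}), this is the first estimate.

By (\ref{w}), $|\cL_V\Gamma|\lesssim1$ and $|\cL_V^2\Gamma|\lesssim1/w$. Differentiating the inverse and using $\|A\|\leq1/w$, we get for $j=1,2$
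$$
|(\cL_V^j\Gamma^{-1})(v,v)|\lesssim w^{1-j}|Av|^2\leq w^{-j}g(v,v).
$$
The second term of $g$ is $\sum_i\beta_i^2$, where $\beta_i=w^{-1}dF_i$. For $j\leq2$,
$$
\cL_V^j\beta_i=\sum_{t=0}^j\binom jt\,V^t(w^{-1})\,d(V^{j-t}F_i),\qquad |V^t(w^{-1})|\lesssim w^{-1-t}.
$$
Use $|dF_i(v)|\leq w\,g(v,v)^{1/2}$ in the term $t=j$, and $|v|\lesssim g(v,v)^{1/2}$ in the others. This gives $|\cL_V^j\beta_i(v)|\lesssim w^{-j}g(v,v)^{1/2}$, and Leibniz' rule finishes the proof. \ep

Fix $1\leq k\leq2n$, and let $\mathcal G$ be the bundle of $k$-planes in $TM$. Through the differential of its flow, a vector field $V$ lifts to a field $\hat V$ on $k$-vectors and on $\mathcal G$. The lift of (\ref{sde}) has generator
$$
\cA_\eps=\hat X_H+\eps^2\hat V_0+\frac{\eps^2}2\sum_{l=1}^d\hat V_l^2 .
$$
For $\bv=v_1\wedge\dots\wedge v_k\neq0$ spanning a plane $P$, let $\ell(\bv)=\frac12\log\det(g(v_i,v_j))$. Differentiating the determinant, we find
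\begin{equation}\label{dl}
\hat V\ell=\tfrac12\tr(\cL_Vg|_P),\qquad
\hat V^2\ell=\tfrac12\tr(\cL_V^2g|_P)-\tfrac12\tr\big((\cL_Vg|_P)^2\big),
\end{equation}
where the forms are written in a $g$-orthonormal basis of $P$. Thus $Q_\eps=\cA_\eps\ell$ is a continuous function on $\mathcal G$.

\begin{prop}\label{dom}
There is $G\in L^1(\fm)$, independent of $\eps$, such that $|Q_\eps(x,P)|\leq\eta\,G(x)$.
\end{prop}

\pf{} By (\ref{dl}) and Lemma \ref{met},
\begin{equation}\label{Q}
|Q_\eps|\lesssim\frac{w}{w+\sigma^2}+\frac{\eta^3}{w^2}.
\end{equation}
The second term is at most $\eta|\Delta|^{-2\alpha}$. Where $|\Delta|\geq\eta$, we have $w\lesssim\eta\sigma^\alpha$, and the first term is $\lesssim\eta\sigma^{\alpha-2}$. Where $|\Delta|<\eta$, we have $w\leq2\eta^{1+\alpha}$, and the first term is at most
$(w/\sigma^2)^{1/(1+\alpha)}\leq2\eta\,\sigma^{-2/(1+\alpha)}$. So we can take
$$
G=CR^C\big(|\Delta|^{-2\alpha}+\sigma^{\alpha-2}+\sigma^{-2/(1+\alpha)}\big).
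$$
It is integrable by {\bf H2}, {\bf H3} and H\"older's inequality. \ep

The next lemma is a version of the Furstenberg--Khasminskii formula \cite{kh}.

\begin{lem}\label{fk}
There is a probability measure $\hat\nu_\eps$ on $\mathcal G$, with marginal $\nu_\eps$, such that
\begin{equation}\label{stat}
\int\cA_\eps f\,d\hat\nu_\eps=0\qquad\mbox{for all } f\in C_c^\infty(\mathcal G),
\end{equation}
and $\lambda_1(\eps)+\dots+\lambda_k(\eps)=\int Q_\eps\,d\hat\nu_\eps$.
\end{lem}

\pf{} Choose $x_0$ with law $\nu_\eps$, and then a plane $P_0$ with the rotation invariant law for $g_0$, independently of the future noise. Let $\bv_0$ be a unit $k$-vector spanning $P_0$, and let $\bv_t=\wedge^k\Phi_t\,\bv_0$. By the singular value decomposition,
$$
\|\wedge^k\Phi_t\|\,|g_0(\bv_0,\mathbf e)|\leq|\bv_t|\leq\|\wedge^k\Phi_t\|
$$
for a unit decomposable $\mathbf e$ depending only on $\Phi_t$. The mean of $\log|g_0(\bv_0,\mathbf e)|$ over $P_0$ is a finite constant. Hence $t^{-1}\E\log|\bv_t|$ tends to (\ref{defl}).

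For fixed $\eps$, the functions $Q_\eps$, $\hat V_l\ell$ and $\ell(\bv)-\log|\bv|$ are bounded by $C_\eps R^C$, since $w\geq\eta^{1+\alpha}$. So the stochastic integral in It\^o's formula for $\ell(\bv_t)$ has mean zero, and
$$
\frac1t\,\E\log|\bv_t|=\int Q_\eps\,d\mu_t+O(1/t),
$$
where $\mu_t$ is the average over $[0,t]$ of the laws of the process on $\mathcal G$. All $\mu_t$ have marginal $\nu_\eps$ and the fibres are compact. Thus the $\mu_t$ are tight and $Q_\eps$ is uniformly integrable. Any limit point has the required properties, (\ref{stat}) following from Dynkin's formula. \ep

\section{Nilpotent Cocycles}\label{nil}

We now fix a torus and study (\ref{Y}). Let $\mathrm{Gr}$ be the Grassmannian of $k$-planes in $\R^{2n}$. Let $\bar\cA$ be the generator of the process induced by $Y_s$ on $k$-vectors and on $\mathrm{Gr}$.

We use two facts on random products, see \cite{gr}, \cite{gm} and \cite[Chapters 4 and 10]{bq}. Let $\mathbb G$ be $Sp(2n,\R)$ or $SL(2n,\R)$. Consider independent identically distributed elements of $\mathbb G$ with integrable log-norm, whose support generates a Zariski dense semigroup. Then:
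\begin{enumerate}
\item[(A)] The $2n$ Lyapunov exponents of the product are distinct.
\item[(B)] In an irreducible representation of $\mathbb G$, every fixed non-zero vector grows at the top rate of that representation, almost surely and in $L^1$.
\end{enumerate}

\begin{prop}\label{coc}
Suppose $\mathfrak g\supset\mathfrak{sp}(2n,\R)$. Then $\Lambda_1>\dots>\Lambda_n>0$ and $\Lambda_{2n+1-k}=-\Lambda_k$. Moreover, let $\ell_*(\bv)$ be the logarithm of the length of $\bv$ for some scalar product on $\R^{2n}$. Every stationary probability measure $\pi$ on $\mathrm{Gr}$ satisfies
\begin{equation}\label{pi}
\int\bar\cA\ell_*\,d\pi=\Lambda_1+\dots+\Lambda_k .
\end{equation}
\end{prop}

\pf{} The elements of $\mathfrak g$ are traceless, and no Lie algebra lies strictly between $\mathfrak{sp}(2n,\R)$ and $\mathfrak{sl}(2n,\R)$. So $\mathfrak g$ is the Lie algebra of one of the two groups $\mathbb G$, and $Y_s\in\mathbb G$.

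By the Stroock--Varadhan support theorem, the support of $Y_1$ contains $e^{L(B)}e^N$ for all $B\in\mathcal B$: use controls concentrated near time $1$. The Zariski closure of the semigroup it generates is a group. This group contains $e^N$, hence every $e^{L(B)}$, and also every $e^{tN}$ since $N$ is nilpotent. It is therefore $\mathbb G$, and (A), (B) apply.

Conjugation by $J=\operatorname{diag}(1_n,-1_n)$ changes the signs of $N$ and $L(B)$. Reversing the order of the Brownian increments, we see that $Y_s^{-1}$ has the law of $JY_sJ$. So the spectrum is symmetric, and (A) gives the first assertion.

We show next that every decomposable $\bv\neq0$ grows at rate $\Lambda_1+\dots+\Lambda_k$. For $SL(2n,\R)$ this is (B), because $\wedge^k\R^{2n}$ is irreducible. Let $\mathbb G=Sp(2n,\R)$. The representations $\wedge^k$ and $\wedge^{2n-k}$ are isomorphic by a map preserving decomposability, so we may assume $k\leq n$.

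The isotropic $k$-vectors span an irreducible subspace $\mathcal W$, whose orthogonal complement is invariant. The first $k$ singular directions of a symplectic matrix can be chosen to span an isotropic plane. Hence the top rate in $\mathcal W$ is $\Lambda_1+\dots+\Lambda_k$, and by (B) it suffices to check that $\bv\notin\mathcal W^\perp$. Let $(e_i,f_i)$ be the standard symplectic basis. Up to the action of $\mathbb G$, the plane of $\bv$ is spanned, for some $0\leq j\leq k/2$, by
$$
e_i,\ f_i\quad(i\leq j),\qquad e_{2j+1},\dots,e_k .
$$
The vectors $e_i+e_{j+i}$, $f_i-f_{j+i}$ $(i\leq j)$, $e_{2j+1},\dots,e_k$ span an isotropic plane. Their exterior product is not orthogonal to $\bv$, as required.

Finally, by It\^o's formula and stationarity,
$$
\int\bar\cA\ell_*\,d\pi=\frac1s\int\E\big[\ell_*(\wedge^kY_s\bv)-\ell_*(\bv)\big]\,d\pi .
$$
The expectation is at most $s\sup|\bar\cA\ell_*|$ in modulus. Letting $s\to\infty$ through the integers gives (\ref{pi}) by dominated convergence. \ep

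For Hamiltonian noise, $V_l=X_{K_l}$ for $l\geq1$, we have $B^l=-\partial_\theta^2K_l$. Let $\cM$ be the set of $m\in\mathbb Z^n\setminus\{0\}$ for which some $K_l$ has a non-zero $m$-th Fourier coefficient on the torus. Then $\mathcal B$ is spanned by the matrices $mm^T$, $m\in\cM$.

\begin{lem}\label{lie}
Suppose that the noise is Hamiltonian, that $\det\Omega\neq0$ and that $\cM$ spans $\R^n$. Suppose that $\cM$ has no partition into non-empty sets $\cM_1,\cM_2$ with $m_1\cdot\Omega m_2=0$ for all $m_i\in\cM_i$. Then $\mathfrak g=\mathfrak{sp}(2n,\R)$.
\end{lem}

\pf{} Let $\mathcal J=\{B:L(B)\in\mathfrak g\}$. We have
\begin{equation}\label{jor}
[L(B'),[N,L(B)]]=L(B'\Omega B+B\Omega B').
\end{equation}
Let $E\neq0$ be maximal among the subspaces spanned by elements of $\cM$ such that $ee^T\in\mathcal J$ for all $e\in E$. Suppose $E\neq\R^n$. The hypothesis, applied to $\cM\cap E$ and $\cM\setminus E$, gives $m\in\cM\setminus E$ with $m\cdot\Omega e\neq0$ for $e$ in a dense subset of $E$. By (\ref{jor}), $me^T+em^T\in\mathcal J$ for these $e$, hence for all $e\in E$. So $E+\R m$ contradicts maximality.

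Thus $\mathcal J$ contains all symmetric matrices $B$. The only non-zero block of $[N,[N,L(B)]]$ is the upper right block $-2\Omega B\Omega$, which also runs over all symmetric matrices. These two families generate $\mathfrak{sp}(2n,\R)$. \ep

\section{Averaging}\label{ave}

We work in one action-angle chart and write tangent vectors as
\begin{equation}\label{v}
v=\xi\cdot\partial_\theta+\eta\,\zeta\cdot\partial_I .
\end{equation}
This identifies the part of $\mathcal G$ above the chart with $\T^n\times\mathcal U\times\mathrm{Gr}$. For a matrix $Z$ acting on $(\xi,\zeta)$, let $Z^\sharp$ be the vector field it induces on $k$-vectors and on $\mathrm{Gr}$. The variational equations give
\begin{equation}\label{lift}
\hat X_H=\omega\cdot\partial_\theta+\eta N^\sharp,\qquad
\hat V_l=\eta^{-1}L(B^l)^\sharp+O(1),
\end{equation}
where $O(1)$ is a smooth vector field, polynomial in $\eta$. Since $\eps^2=\eta^3$,
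\begin{equation}\label{exp}
\cA_\eps=\omega\cdot\partial_\theta+\eta\cA^1+O(\eta^2),\qquad
\cA^1=N^\sharp+\frac12\sum_{l=1}^d\big(L(B^l)^\sharp\big)^2 .
\end{equation}
The remainder is a second order operator, with coefficients $O(\eta^2)$ on compact sets. The operator $\cA^1$ contains no derivative in $\theta$ or $I$. By (\ref{cov}), $\langle\cA^1\rangle=\bar\cA$.

\begin{lem}\label{av}
Assume {\bf H1}, {\bf H2}, and that $\det\Omega\neq0$ $\nu$-almost everywhere in the chart. Let $\hat\nu_\eps$ have marginal $\nu_\eps$ and satisfy (\ref{stat}). Then $\nu$ is invariant under translations of $\theta$, and every vague limit point of $\hat\nu_\eps$ on $\T^n\times\mathcal U\times\mathrm{Gr}$ has the form
$$
\hat\nu_0=\nu(d\theta\,dI)\,\pi_I(dP),
$$
where $\pi_I$ is stationary for (\ref{Y}) for $\nu$-almost every $I$.
\end{lem}

\pf{} The marginal of $\hat\nu_0$ is $\nu$. Let $f\in C_c^\infty(\mathcal U\times\mathrm{Gr})$ and $m\in\mathbb Z^n\setminus\{0\}$. Apply (\ref{stat}) to $e^{im\cdot\theta}f$ and let $\eps\to0$ to obtain
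$$
\int(m\cdot\omega(I))\,e^{im\cdot\theta}f(I,P)\,d\hat\nu_0=0 .
$$
Where $\det\Omega\neq0$, the set $\{m\cdot\omega=0\}$ is a hypersurface. Since $\nu\leq\fm$, this set is $\nu$-null. So the projection of $e^{im\cdot\theta}\hat\nu_0$ to $\mathcal U\times\mathrm{Gr}$ vanishes for every $m\neq0$. Hence $\hat\nu_0$ is invariant under translations of $\theta$, and it disintegrates as stated.

Next apply (\ref{stat}) to $f$ itself and divide by $\eta$. In the limit,
$$
0=\int\cA^1f\,d\hat\nu_0=\int\bar\cA f\,d\hat\nu_0 .
$$
Take $f=f_1(I)f_2(P)$, with $f_2$ in a countable dense subset of $C^\infty(\mathrm{Gr})$. For almost every $I$, we get $\int\bar\cA f_2\,d\pi_I=0$ for all smooth $f_2$. The semigroup of the process preserves $C^\infty(\mathrm{Gr})$, so $\pi_I$ is stationary. \ep

\begin{lem}\label{loc}
Assume {\bf H1}--{\bf H4} and let the chart lie in $M_*$. For $\hat\nu_\eps$ as in Lemma \ref{fk} and $\chi\in C_c(\mathcal U)$,
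$$
\lim_{\eps\to0}\eta^{-1}\int\chi(I)\,Q_\eps\,d\hat\nu_\eps=\int\chi\,(\Lambda_1+\dots+\Lambda_k)\,d\nu .
$$
Moreover $|\Lambda_1+\dots+\Lambda_k|\leq\langle G\rangle$ holds $\nu$-almost everywhere in the chart.
\end{lem}

\pf{} Let $\Pi$ be the $g_0$-orthogonal projection on the normal space of the torus. Then
$$
A=X(X^*X)^{-1}(w+X^*X)^{-1}X^*+w^{-1}\Pi .
$$
Put $F'=\partial F/\partial I$, so that $Xu=(F'^Tu)\cdot\partial_\theta$. For $v$ as in (\ref{v}), we have $\Pi v=\eta\,\Pi(\zeta\cdot\partial_I)$ and $dF(v)=\eta F'\zeta$. Since $\Delta\neq0$, the matrix of $g$ in the coordinates $(\xi,\zeta)$ is a smooth function of $\eta$ up to $\eta=0$, with values in $C^2_{\rm loc}(\T^n\times\mathcal U)$. At $\eta=0$ it equals
$$
g_*=|(F'^T)^{-1}\xi|^2+|\Delta|^{-2\alpha}|F'\zeta|^2 ,
$$
which is positive definite and independent of $\theta$.

Consequently $\ell=\ell_*+\eta\,\ell_1(\theta,I,P)+O(\eta^2)$ in $C^2_{\rm loc}$, where $\ell_*$ is the logarithm of the $g_*$-length. By (\ref{exp}),
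$$
\eta^{-1}Q_\eps\longrightarrow Q_0=\omega\cdot\partial_\theta\ell_1+\cA^1\ell_*
$$
uniformly on compact sets, and $\langle Q_0\rangle=\bar\cA\ell_*$. By Lemma \ref{av} and (\ref{pi}), $\int\chi Q_0\,d\hat\nu_0$ has the stated value for every limit point $\hat\nu_0$. This proves the convergence. The last assertion follows from (\ref{pi}) and $|Q_0|\leq G$. \ep

\subsection{End of the Proof}

Under {\bf H1}--{\bf H3}, Lemma \ref{fk} and Proposition \ref{dom} give
$$
|\lambda_1(\eps)+\dots+\lambda_k(\eps)|\leq\eta\int G\,d\fm
$$
for each $k$. This is the first assertion of Theorem \ref{th}.

Assume now {\bf H4}. Since $\nu$ is invariant under translations of the angles, $\int\langle G\rangle\,d\nu=\int G\,d\nu<\infty$. So the $\Lambda_k$ are integrable. Choose a locally finite partition of unity $(\chi_i)$ on $M_*$, each $\chi_i$ being a compactly supported function of the actions of one chart. For every $j$,
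$$
\eta^{-1}\Big|\int\Big(1-\sum_{i\leq j}\chi_i\Big)Q_\eps\,d\hat\nu_\eps\Big|
\leq\int\Big(1-\sum_{i\leq j}\chi_i\Big)G\,d\fm .
$$
The right hand side is independent of $\eps$ and tends to zero as $j\to\infty$. Applying Lemma \ref{loc} to each $\chi_i$, we obtain
$$
\eta^{-1}\big(\lambda_1(\eps)+\dots+\lambda_k(\eps)\big)\longrightarrow\int(\Lambda_1+\dots+\Lambda_k)\,d\nu .
$$
Subtracting the relations for $k$ and $k-1$ gives the limit of $\eta^{-1}\lambda_k$. The properties of the $c_k$ follow by integrating those of Proposition \ref{coc}. \ep

\section{Applications}\label{app}

\subsection{Compact Analytic Systems}

\pf{ of Corollary \ref{c1}} We start with {\bf H2}. The argument uses first integrals in $H^1$, as is customary for large incompressible drifts \cite{bhn}, and standard elliptic techniques \cite[Chapter 8]{gt}.

By ellipticity, (\ref{sde}) has a unique stationary measure, with a smooth positive density $\rho_\eps$. It satisfies
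\begin{equation}\label{weak}
\int\rho_\eps\,X_Hf=\eps^2\mathcal E(\rho_\eps,f),\qquad
\mathcal E(\rho,f)=\int(\mathsf a\nabla\rho-\rho\,\mathsf b)\cdot\nabla f,
\end{equation}
for all $f\in H^1(M)$. Here $\mathsf a>0$ and $\mathsf b$ are smooth and independent of $\eps$. For $f=\rho_\eps^{j-1}$, $j\geq2$, the left hand side vanishes because $X_H$ preserves volume. This gives $\|\nabla\rho_\eps^{j/2}\|_2\leq Cj\|\rho_\eps^{j/2}\|_2$. The case $j=2$ and Nash's inequality bound $\rho_\eps$ in $H^1$. Moser's iteration then bounds it in $L^\infty$. So we can take for $\fm$ a multiple of the volume.

By (\ref{weak}), a weak limit point $\rho\in H^1$ satisfies $X_H\rho=0$, and $\mathcal E(\rho,f)=0$ whenever $f\in H^1$ and $X_Hf=0$. Let $u$ be the difference of two limit points. Testing with $f=u^+/(u^++\delta)$ gives
$$
\|\nabla\log(1+u^+/\delta)\|_2\leq C
$$
uniformly in $\delta>0$. The logarithm vanishes on $\{u\leq0\}$, which has positive volume because $\int u=0$. By Poincar\'e's inequality it stays bounded in $L^2$ as $\delta\to0$. Hence $u^+=0$, so $u=0$, and $\nu_\eps$ converges.

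We turn to {\bf H3}(a). By the analytic normal form theorem (see \cite{vey}), near a non-degenerate singular point $F$ is, up to local diffeomorphisms of source and target, a product of regular factors and of the quadratic maps $x^2+y^2$, $xy$ on $\R^2$ and $z_1z_2$ on $\mathbb C^2$. So $\sigma$ is comparable to the smallest of the distances to the origin in the singular factors. These have dimension $2$ or $4$, so $\sigma^{-r}$ is integrable for $r<2$.

For {\bf H3}(b), let $\Sigma$ be the set of critical values of $F$. It is a compact subanalytic null set. The subanalytic function $D=\operatorname{dist}(F,\Sigma)$ vanishes where $\sigma$ does, so $D^j\leq C\sigma$ for some $j\geq3$ by \L ojasiewicz's inequality \cite{bm}. Since $F$ is a submersion almost everywhere, $\{D=0\}$ is null, hence of positive codimension. The same inequality bounds $D$ from below by a power of the distance to this set. So a small negative power of $D$ is integrable. We can take for $\Delta_0$ the $j$-th power of Whitney's regularized distance to $\Sigma$. \ep

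\noindent{\bf Remark:} Some degenerate singularities are covered too. For the parabolic model $F=(I,\,y^2+x^3+Ix)$, $\sigma$ is comparable to $|y|+|3x^2+I|$, and $\sigma^{-r}$ is again integrable for $r<2$.

\subsection{Langevin Dynamics}

Equation (\ref{lan}) is (\ref{sde}) with $V_0=-p\cdot\partial_p$ and the Hamiltonian noise $K_l=-\sqrt{2T}\,q_l$. So $\cM$ is the set of non-zero Fourier modes of $q$ on the torus.

\begin{lem}\label{spl}
Let $U$ be analytic and not split. Then $\mathfrak g=\mathfrak{sp}(2n,\R)$ on every non-resonant Liouville torus with $\det\Omega\neq0$.
\end{lem}

\pf{} Along an orbit, the tangent planes of the torus form a Lagrangian family of Jacobi fields. The kinetic energy is positive definite, so the focal times of such a family are isolated. Hence $\partial_\theta q$ is invertible on a non-empty open set. In particular $\cM$ spans $\R^n$.

Suppose that $\cM$ has a partition of the kind excluded in Lemma \ref{lie}, and let $S_i$ be the span of $\cM_i$. A vector in $S_1\cap S_2$ is $\Omega$-orthogonal to $\R^n$, so $\R^n=S_1\oplus S_2$. In particular $\cM_i=-\cM_i$. Write $q=\langle q\rangle+q^{(1)}+q^{(2)}$, where the real function $q^{(i)}$ has its modes in $\cM_i$. On the torus, $p=\omega\cdot\partial_\theta q$.

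Let $\partial_i=u_i\cdot\partial_\theta$, with $u_1\in S_2^\perp$ and $u_2\in S_1^\perp$. Since the torus is Lagrangian, $\partial_1q\cdot\partial_2p=\partial_2q\cdot\partial_1p$. The Fourier coefficient of this identity at $m_1+m_2$, with $m_i\in\cM_i$, reads
$$
(u_1\cdot m_1)(u_2\cdot m_2)\,\big(\omega\cdot(m_2-m_1)\big)\;\hat q(m_1)\cdot\hat q(m_2)=0 .
$$
The first two factors can be made non-zero, and the third is non-zero by non-resonance. So the values of $q^{(1)}$ and $q^{(2)}$ span orthogonal non-zero subspaces $E_1$ and $E_2$.

The matrix $\partial_\theta q$ maps $S_2^\perp$ into $E_1$ and $S_1^\perp$ into $E_2$. Where it is invertible, both maps are onto and $E_1\oplus E_2=\R^n$. By Newton's equation, the $E_1$-component of $\nabla U(q)$ is $-(\omega\cdot\partial_\theta)^2q^{(1)}$, which is annihilated by every $\partial_2$. Therefore $U''(E_1,E_2)=0$ on an open subset of $\R^n$, and everywhere by analyticity. So $U$ splits, a contradiction. Lemma \ref{lie} now applies. \ep

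\pf{ of Corollary \ref{c2}} In the exponential case, use $z_i=e^{a_i\cdot q}$ as variables. In both cases $F$, its derivatives in $(q,p)$, $\sigma$ and the density of Lebesgue measure are continuous semialgebraic functions. For such a function, the supremum of its modulus over the compact set $\{H\leq h\}$ is semialgebraic in $h$. So the function is bounded by a power of $2+|H|$, and {\bf H1} holds.

We also use the following consequence of \cite{clr}. If $f\geq0$ is semialgebraic and $\int_{H\leq h}f\,dq\,dp$ is finite for all $h$, then this integral is a polynomial in subanalytic functions of $h$ and their logarithms. It thus grows at most polynomially, and $f$ is integrable for the Gibbs measure $\nu\propto e^{-H/T}dq\,dp$. Applied to powers of $R$, this gives {\bf H2} with $\nu_\eps=\fm=\nu$. Applied to $\sigma^{-r}$ with $r$ rational, it gives {\bf H3}(a).

By Sard's theorem, the semialgebraic set of critical values of $F$ lies in the zero set of a non-zero polynomial $\Delta_0$. The semialgebraic \L ojasiewicz inequality \cite[Section 2.6]{bcr} bounds a power of $|\Delta_0\circ F|$ by $\sigma$ times a continuous semialgebraic function. Replacing $\Delta_0$ by this power, we get $|\Delta|\lesssim\sigma$. As $\Delta$ is a non-zero polynomial or Laurent polynomial, $|\Delta|^{-\kappa}$ is locally integrable for a small rational $\kappa$ depending only on its degree. Hence {\bf H3}(b) holds. Almost every torus is non-resonant because $\det\Omega\neq0$ almost everywhere, so Lemma \ref{spl} gives {\bf H4}.

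For the Toda lattice, take as $F_i$ the $n$ non-constant coefficients of the characteristic polynomial of the Lax matrix, normalized so that $F_1=H$. They are polynomials in $p$ and the $e^{q_j-q_{j+1}}$. Henrici and Kappeler \cite{hk1} constructed global analytic canonical coordinates $(x_i,y_i)\in\R^{2n}$, with actions $I_i=(x_i^2+y_i^2)/2$. These actions are contour integrals around the spectral gaps, with integrands determined by the characteristic polynomial. They are thus locally analytic functions of $F$, also where gaps are closed. It follows that $\sigma\geq c\min_iI_i^{1/2}$ on compact sets, so $\sigma^{-r}$ is locally integrable for $r<2$. The matrix $\Omega$ is positive definite wherever all $I_i>0$, by \cite{hk2}.

It remains to see that $U$ does not split. Write $U=\sum_je^{a_j\cdot q}$ with $a_j\cdot q=q_j-q_{j+1}$. The exponentials are linearly independent. So if $U''(E_1,E_2)=0$ for an orthogonal decomposition, each $a_j$ lies in $E_1$ or in $E_2$. Consecutive $a_j$ are not orthogonal and the $a_j$ span the space. Hence one of the $E_i$ is zero. \ep

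\subsection{A Degenerate Saddle}

\begin{prop}\label{deg}
Let $M=\T^2$, $H=\sin^4x-\sin^4y$, $V_0=0$ and $V_l=X_{K_l}$, where the $K_l$ form a basis of the real trigonometric polynomials of degree at most $2$. Then $\eps^{-2/3}\lambda_1(\eps)\to\infty$ as $\eps\to0$.
\end{prop}

\pf{} Here $\nu_\eps=\nu$ is the normalized area. Consider the closed orbits around $(\pi/2,0)$ with small energy $h>0$. Their period is
$$
\tau(h)=\int_0^{(1-h)^{1/4}}\frac{dv}{u^3\sqrt{(1-u^2)(1-v^2)}},\qquad u=(h+v^4)^{1/4}.
$$
The part $v\leq1/2$ has derivative asymptotic to $-ch^{-3/2}$, with $c>0$. The rest is a passage time near a non-degenerate saddle, whose derivative is $O(1/h)$. The $2$-jets of the $K_l$ span all $2$-jets at each point, so the last factor in (\ref{plan}) is bounded from below. Thus $\Omega b\neq0$ on this family, and
\begin{equation}\label{div}
\int|\Omega b|^{2/3}\,d\nu=\infty .
\end{equation}

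Take $k=1$. The lifts $\hat V_l$ span the tangent spaces of $\mathcal G$, so there is a unique stationary measure $\hat\nu_\eps$, with a smooth positive density $f$. For an area preserving flow on a surface, the Fisher information identity of \cite{bbp} reads
$$
2\lambda_1(\eps)=\frac{\eps^2}2\sum_l\int\frac{|\hat V_l^*f|^2}{f}.
$$
Integrating by parts and using Young's inequality, we get for any smooth functions $\psi_l$
\begin{equation}\label{fi}
2\lambda_1(\eps)\geq\eps^2\sum_l\int\Big(\hat V_l\psi_l-\frac12\psi_l^2\Big)\,d\hat\nu_\eps .
\end{equation}

On our family of orbits, put $a=(b^2/\Omega)^{1/3}$ and $z=\zeta/(a\xi)$. Under (\ref{lim}), the variable $z$ has generator $|\Omega b|^{2/3}(\frac12\partial_z^2-z^2\partial_z)$. Its unique stationary law $\pi$ on the projective line is therefore independent of the orbit. Since $\pi(\R)=1$, $\pi$ is not translation invariant. So there is $\psi\in C_c^\infty(\R)$ with $\int\psi'\,d\pi>0$. After multiplying $\psi$ by a small constant, $c'=\int(\psi'-\psi^2/2)\,d\pi>0$.

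Let $0\leq\chi(I)\leq1$ be smooth with compact support in the family. Insert $\psi_l=\eta^{-1}\chi\,a^{-1}B^l\psi(z)$ in (\ref{fi}). By (\ref{lift}) and Lemma \ref{av}, which does not use {\bf H3},
$$
\liminf_{\eps\to0}\,2\eta^{-1}\lambda_1(\eps)\geq c'\int\chi\,\frac{b^2}{a^2}\,d\nu=c'\int\chi\,|\Omega b|^{2/3}\,d\nu .
$$
By (\ref{div}), the right hand side can be made arbitrarily large. \ep

\begin{thebibliography}{99}

\bibitem{bg} P. H. Baxendale, L. Goukasian, Lyapunov exponents for small random perturbations of Hamiltonian systems, {\em Ann. Probab.} {\bf 30} (2002), 101--134.

\bibitem{bbp} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations, {\em Invent. Math.} {\bf 227} (2022), 429--516.

\bibitem{bq} Y. Benoist, J.-F. Quint, {\em Random Walks on Reductive Groups}, Springer, 2016.

\bibitem{bhn} H. Berestycki, F. Hamel, N. Nadirashvili, Elliptic eigenvalue problems with large drift and applications to nonlinear propagation phenomena, {\em Commun. Math. Phys.} {\bf 253} (2005), 451--480.

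\bibitem{bm} E. Bierstone, P. Milman, Semianalytic and subanalytic sets, {\em Publ. Math. IH\'ES} {\bf 67} (1988), 5--42.

\bibitem{bcr} J. Bochnak, M. Coste, M.-F. Roy, {\em Real Algebraic Geometry}, Springer, 1998.

\bibitem{ce} D. Chemnitz, M. Engel, Positive Lyapunov exponent in the Hopf normal form with additive noise, {\em Commun. Math. Phys.} {\bf 402} (2023), 1807--1843.

\bibitem{clr} G. Comte, J.-M. Lion, J.-P. Rolin, Nature log-analytique du volume des sous-analytiques, {\em Illinois J. Math.} {\bf 44} (2000), 884--888.

\bibitem{gt} D. Gilbarg, N. Trudinger, {\em Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{go} T. Goldfriend, Effective stochastic model for chaos in the Fermi--Pasta--Ulam--Tsingou chain, arXiv:2107.12489.

\bibitem{gk} T. Goldfriend, J. Kurchan, Quasi-integrable systems are slow to thermalize but may be good scramblers, arXiv:1909.02145.

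\bibitem{gm} I. Ya. Gol'dsheid, G. A. Margulis, Lyapunov indices of a product of random matrices, {\em Russian Math. Surveys} {\bf 44}:5 (1989), 11--71.

\bibitem{gr} Y. Guivarc'h, A. Raugi, Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence, {\em Z. Wahrsch. Verw. Gebiete} {\bf 69} (1985), 187--242.

\bibitem{hk1} A. Henrici, T. Kappeler, Global Birkhoff coordinates for the periodic Toda lattice, {\em Nonlinearity} {\bf 21} (2008), 2731--2758.

\bibitem{hk2} A. Henrici, T. Kappeler, Nekhoroshev theorem for the periodic Toda lattice, {\em Chaos} {\bf 19} (2009), 033120.

\bibitem{j} A. Joye, General adiabatic evolution with a gap condition, {\em Commun. Math. Phys.} {\bf 275} (2007), 139--162.

\bibitem{kh} R. Z. Khas'minskii, Necessary and sufficient conditions for the asymptotic stability of linear stochastic systems, {\em Theory Probab. Appl.} {\bf 12} (1967), 144--147.

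\bibitem{lk} K.-D. Nguyen Thu Lam, J. Kurchan, Stochastic perturbation of integrable systems: a window to weakly chaotic systems, {\em J. Stat. Phys.} {\bf 156} (2014), 619--646.

\bibitem{pw} M. Pinsky, V. Wihstutz, Lyapunov exponents of nilpotent It\^o systems, {\em Stochastics} {\bf 25} (1988), 43--57.

\bibitem{vey} J. Vey, Sur certains syst\`emes dynamiques s\'eparables, {\em Amer. J. Math.} {\bf 100} (1978), 591--614.

\end{thebibliography}

\end{document}
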